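\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Developments of jumps and the Markov type\\ of nonnegatively curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study stationary reversible Markov chains mapped into Alexandrov spaces of nonnegative curvature, with no assumption on the dimension, the smoothness or the size of the jumps. We prove that at every time $n$ the mean square displacement is at most $n$ times the mean square of one jump. This answers a question of Andoni, Naor and Neiman (2018) and lowers their bound $2.08\ldots$ for the Markov type $2$ constant to the optimal value $1$. The main difficulty lies in the odd times, at which a path is centered at a jump and not at a point. We overcome it by a second result, a comparison inequality for two distributions attached to the ends of a geodesic. It is obtained by developing the configuration from a Euclidean space at each point of the geodesic.
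\end{abstract}

\section{Introduction and main theorems}\label{intro}

Markov type was introduced by Ball \cite{Ball} in order to extend Lipschitz maps. It measures how fast a reversible Markov chain can spread in a metric space. Hilbert spaces have Markov type $2$ with constant $1$ \cite{Ball}, and $2$-uniformly smooth Banach spaces and trees have Markov type $2$ with larger constants \cite{NPSS}. Ohta and Pichot \cite{OP} showed that a geodesic space with constant $1$ must have nonnegative curvature in the sense of Alexandrov. In the other direction, Ohta \cite{Oh1} proved that nonnegatively curved spaces have Markov type $2$ with a universal constant. Andoni, Naor and Neiman \cite{ANN} suggested that this constant is $1$, and the problem is stated as a question in the introduction of \cite{Z1}. The purpose of this article is to answer it affirmatively.

In what follows, $(Z_n)_{n\geq 0}$ is a stationary reversible Markov chain on a finite set $S$, with transition matrix $P$ and stationary distribution $\pi$. Thus $\pi_xP(x,y)=\pi_yP(y,x)$, and we may assume $\pi_x>0$ for all $x\in S$. For a metric space $(M,d)$ and maps $g,h\colon S\to M$, we set
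\[
\cE_n(g,h):=\E\left[d(g(Z_0),h(Z_n))^2\right].
\]
By reversibility, $\cE_n(g,h)=\cE_n(h,g)$.

\begin{dfn}[\cite{ANN,Z1}]\label{defM}
The Markov type $2$ constant $M_2(M,n)$ of $M$ at time $n\geq 1$ is the infimum of all $K>0$ such that
\[
\cE_n(f,f)\leq K^2n\,\cE_1(f,f)
\]
for every such chain and every $f\colon S\to M$. We put $M_2(M):=\sup_{n}M_2(M,n)$.
\end{dfn}

Ball's original definition concerns an average of $\cE_n$ over a geometrically distributed time. As far as constants are concerned, Definition~\ref{defM} is the stronger requirement. The general passage from the averaged inequality to a fixed time costs a factor $2\sqrt{\e}$; see \cite[Section 2]{Oh1}.

A \emph{geodesic} is a minimizing curve $\gamma\colon[0,1]\to M$ of constant speed, possibly zero, and $|\gamma|$ denotes its length. An \emph{Alexandrov space of nonnegative curvature} is a complete length space satisfying the $\mathrm{CBB}(0)$ comparison of \cite{AKP}. For a geodesic space, this comparison says that
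\[
t\mapsto d(z,\gamma(t))^2-t^2|\gamma|^2
\]
is concave for every point $z$ and every geodesic $\gamma$. We assume neither local compactness nor finite dimension. Incomplete geodesic spaces with this property are covered by passing to the completion.

\begin{thm}\label{main}
Let $M$ be an Alexandrov space of nonnegative curvature. Then for every stationary reversible Markov chain on a finite set $S$, every $f\colon S\to M$ and every integer $n\geq 1$,
\begin{equation}\label{mainineq}
\E\left[d(f(Z_0),f(Z_n))^2\right]\leq n\,\E\left[d(f(Z_0),f(Z_1))^2\right].
\end{equation}
In particular, if $M$ has at least two points, then $M_2(M,n)=1$ for all $n$, and $M_2(M)=1$.
\end{thm}

The inequality \eqref{mainineq} was obtained in \cite{Oh1} when $n$ is a power of $2$. This led to the bound $M_2(M)\leq 1+\sqrt2$, by an argument credited there to Naor and Peres. To our knowledge, the best published bound is
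\[
M_2(M)\leq\sqrt{1+\sqrt2+\sqrt{4\sqrt2-1}}=2.08\ldots,
\]
due to \cite{ANN}. Zolotov \cite{Z1,Z2} proved $M_2(M)=1$ for compact flat manifolds, for $2$-Wasserstein spaces over $\R^d$ and for quotients of compact Lie groups with bi-invariant metrics. His method rests on lifting the chain, and the finite subsets of all these spaces are approximated by subsets of quotients of Euclidean spaces. For a Riemannian manifold, such an approximation forces the Ma--Trudinger--Wang condition \cite{LPZ}, which is stronger than nonnegative sectional curvature. Theorem~\ref{main} needs no condition of this kind, and by \cite{OP} its curvature hypothesis cannot be weakened for geodesic spaces.

A related treatment of jumps is that of Okazaki \cite{Oka}, which extends \cite{Pic1,PE}. There a jump is recorded as a Euclidean vector, the initial velocity of a geodesic which need not be minimal, and the process on the manifold is recovered from these vectors by development. We use no theorem of \cite{Oka}, but we also record jumps as Euclidean vectors. As an Alexandrov space has no frame bundle, we work with the following notion.

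\begin{dfn}\label{defdev}
Let $c,a_1,\dots,a_m\in M$. A short development of $a_1,\dots,a_m$ at $c$ consists of a $1$-Lipschitz map $\Exp\colon\R^m\to M$ and vectors $u(a_1),\dots,u(a_m)\in\R^m$ such that
\[
\Exp(0)=c,\qquad \Exp(u(a_i))=a_i,\qquad |u(a_i)|=d(c,a_i).
\]
\end{dfn}

At an even time, a path of the chain has a middle point, and its two halves can be compared with martingales starting there. At an odd time the middle of the path is a jump. The two martingales then start at different barycenters, which may be far apart, because barycenters do not depend continuously on the measure in positive curvature. Our second theorem deals with this situation. It compares two distributions attached to the two ends of a geodesic with their Euclidean model, and it is proved by moving the center of the development along the geodesic.

To state it, let $I$ be a finite probability space. We write $\E_I$ for the average over $i\in I$ and $\|\cdot\|_I$ for the $L^2$ norm. For each $i\in I$, let $\gamma_i$ be a geodesic in $M$, let $\mu_i$ and $\nu_i$ be finitely supported probability measures on $M$, and set
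\[
\Phi_i(z):=\int d(z,a)^2\,\mu_i(da),\qquad \Psi_i(z):=\int d(z,b)^2\,\nu_i(db).
\]
The index $i$ is omitted under $\E_I$ and $\|\cdot\|_I$. Derivatives at the ends of $[0,1]$ are one-sided, and they exist by the concavity above.

\begin{thm}\label{main2}
Let $M$ be an Alexandrov space of nonnegative curvature, and let $\beta,D,\tau_0,\tau_1\geq0$ with $(1+\tau_0)(1+\tau_1)\leq2$. Suppose that every family $(z_i)_{i\in I}$ of points of $M$ satisfies
\begin{align}
\E_I\Phi(z)&\geq\E_I\Phi(\gamma(0))-2\beta\|d(z,\gamma(0))\|_I-\tau_0\|d(z,\gamma(0))\|_I^2,\label{hyp0}\\
\E_I\Psi(z)&\geq\E_I\Psi(\gamma(1))-D-\tau_1\|d(z,\gamma(1))\|_I^2.\label{hyp1}
\end{align}
Then
\begin{equation}\label{bipolar}
\begin{split}
\E_I\iint d(a,b)^2\,\mu(da)\nu(db)\leq{}&\E_I\left[|\gamma|^2+\Phi(\gamma(0))+\Psi(\gamma(1))+(\Phi\circ\gamma)'(0)-(\Psi\circ\gamma)'(1)\right]\\
&+3.9\,\beta\sqrt{(1+\tau_1)D}.
\end{split}
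\end{equation}
\end{thm}

In a Euclidean space, the left-hand side of \eqref{bipolar} equals the first line of the right-hand side minus twice the mean inner product of the drifts $\int(a-\gamma(0))\,\mu(da)$ and $\int(b-\gamma(1))\,\nu(db)$. The hypotheses bound the norms of these drifts by $\beta$ and $\sqrt{(1+\tau_1)D}$. So Theorem~\ref{main2} says that the Euclidean estimate survives in nonnegative curvature when the factor $2$ is replaced by $3.9$. The closest earlier work is the bipolar comparison of Lebedeva, Petrunin and Zolotov \cite{LPZ}, where an auxiliary point on the line through the two poles is also used. Their exact comparison holds on nonnegatively curved manifolds for certain configurations of six points, but it can fail for seven. Theorem~\ref{main2} allows any number of points at the price of an error term. The size of the factor $3.9$ matters in the proof of Theorem~\ref{main}.

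The article is arranged as follows. In Section~\ref{prelim} we construct short developments, recall the properties of barycenters, and treat the even times by means of martingales with geodesic jumps. In Section~\ref{proofs} we prove Theorem~\ref{main2} and then apply it in two different ways to prove Theorem~\ref{main}. The one-variable inequality which produces the factor $3.9$ is proved in Section~\ref{appendix}.

\section{Preliminaries on developments and barycenters}\label{prelim}

For geodesics $\gamma$ and $\sigma$ starting at the same point, we put $\ip{\gamma}{\sigma}:=|\gamma||\sigma|\cos\angle(\gamma,\sigma)$, which is understood to be $0$ if one of them is constant. The next proposition lists the facts from Alexandrov geometry that we use. All of them can be found in \cite{AKP} for complete length spaces of arbitrary dimension. Part (2) is due to Lang and Schroeder \cite{LS}; see also \cite{St1}. Part (5) describes the gradient exponential map of Perelman and Petrunin; see also \cite{Pet}.

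\begin{prop}\label{facts}
Let $M$ be an Alexandrov space of nonnegative curvature.
\begin{itemize}
\item[(1)] If the geodesics $\gamma$ and $\sigma$ start at the same point, then for $s,t\in[0,1]$,
\[
d(\gamma(s),\sigma(t))^2\leq s^2|\gamma|^2+t^2|\sigma|^2-2st\ip{\gamma}{\sigma}.
\]
\item[(2)] If the geodesics $\gamma_1,\dots,\gamma_m$ start at the same point and $\lambda_1,\dots,\lambda_m\geq0$, then $\sum_{i,j}\lambda_i\lambda_j\ip{\gamma_i}{\gamma_j}\geq0$.
\item[(3)] Geodesics do not split. In particular, two geodesics which agree at $0$, at $1$ and at some $t\in(0,1)$ coincide.
\item[(4)] Given $a_1,\dots,a_m\in M$, the following holds for a dense set of points $c\in M$. There are geodesics from $c$ to $a_1,\dots,a_m$ whose initial velocities lie in a subcone of the tangent cone $T_cM$ which is isometric to a Euclidean space.
\item[(5)] For every $c\in M$ there is a $1$-Lipschitz map $\mathrm{gexp}_c\colon T_cM\to M$ which sends the initial velocity of each geodesic $\gamma$ starting at $c$ to $\gamma(1)$.
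\item[(6)] For a nonprincipal ultrafilter $\omega$ on $\mathbb N$, the ultrapower $M^\omega$ is a geodesic Alexandrov space of nonnegative curvature, and it contains $M$ isometrically.
\end{itemize}
\end{prop}

\begin{lem}\label{ultra}
The space $M^\omega$ has the following properties.
\begin{itemize}
\item[(1)] Any finitely many points admit a short development at any point.
\item[(2)] Let $a_1,\dots,a_m\in M^\omega$, and let $F(z_1,\dots,z_k)$ be a continuous function of the distances $d(z_j,a_i)$ which tends to $\infty$ as $\max_jd(z_j,a_1)\to\infty$. Then $F$ attains its minimum on $(M^\omega)^k$.
\end{itemize}
\end{lem}

\begin{proof}
Represent each $a_i$ by a bounded sequence $(a_{i,n})_n$ in $M$.

(1) Let $c$ be represented by $(c_n)$. After moving $c_n$ by less than $1/n$, which does not change $c$, we may assume that Proposition~\ref{facts} (4) holds at $c_n$ for $a_{1,n},\dots,a_{m,n}$. Identify the span of the initial velocities $u_{1,n},\dots,u_{m,n}$ with a subspace of $\R^m$. Let $\Exp_n$ be the orthogonal projection onto this subspace followed by $\mathrm{gexp}_{c_n}$. This is a short development at $c_n$. Then the map sending $v$ to the class of $(\Exp_n(v))_n$, together with the vectors $u(a_i):=\lim_\omega u_{i,n}$, is a short development at $c$.

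(2) Along a subsequence of a minimizing sequence, the arrays $(d(z_j,a_i))_{i,j}$ converge to an array $A$. Let $\varepsilon_n$ be the infimum, over $(z_j)\in M^k$, of the sup-distance between $A$ and $(d(z_j,a_{i,n}))_{i,j}$. Since $A$ is a limit of arrays realized in $M^\omega$, we have $\lim_\omega\varepsilon_n=0$. For each $n$ choose a $k$-tuple with error less than $\varepsilon_n+1/n$. These tuples define a point of $(M^\omega)^k$ whose array is $A$, and this point minimizes $F$.
\end{proof}

The conclusions of Theorems~\ref{main} and \ref{main2} are unchanged when $M$ is replaced by $M^\omega$. The hypotheses \eqref{hyp0} and \eqref{hyp1} pass to $M^\omega$ by taking limits along $\omega$. Hence from now on \emph{we assume that $M$ is geodesic and has the two properties in Lemma~\ref{ultra}}.

The next lemma says that the mean jump direction at a barycenter vanishes. It is known (see \cite{Oh2,LPRS}), and we include the short proof.

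\begin{lem}\label{bary}
Let $\lambda_i\geq0$, and let $p$ minimize $\Lambda:=\sum_{i=1}^m\lambda_id(\cdot,a_i)^2$. Let $\gamma_i$ be any geodesic from $p$ to $a_i$. Then for every geodesic $\sigma$ starting at $p$ and every $t\in[0,1]$,
\[
\sum_i\lambda_i\ip{\gamma_i}{\sigma}=0,\qquad \Lambda(\sigma(t))\leq\Lambda(p)+t^2|\sigma|^2\sum_i\lambda_i.
\]
\end{lem}

\begin{proof}
Put $J(\sigma):=\sum_i\lambda_i\ip{\gamma_i}{\sigma}$. By Proposition~\ref{facts} (1),
\[
\Lambda(\sigma(t))\leq\Lambda(p)-2tJ(\sigma)+t^2|\sigma|^2\sum_i\lambda_i.
\]
Since $p$ is a minimizer, $J(\sigma)\leq0$ for every $\sigma$, and in particular $J(\gamma_i)\leq 0$. By Proposition~\ref{facts} (2), for $\varepsilon>0$,
\[
0\leq\sum_i\lambda_iJ(\gamma_i)+2\varepsilon J(\sigma)+\varepsilon^2|\sigma|^2\leq2\varepsilon J(\sigma)+\varepsilon^2|\sigma|^2.
\]
Dividing by $\varepsilon$ and letting $\varepsilon\to0$, we get $J(\sigma)=0$. Both claims follow.
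\end{proof}

For $g\colon S\to M$, choose $g^*(x)$ minimizing $\sum_yP(x,y)d(\cdot,g(y))^2$ for each $x\in S$, and set
\[
V(g):=\min_{h\colon S\to M}\cE_1(g,h)=\cE_1(g,g^*).
\]
If $g_0=g$ and $g_{j+1}=g_j^*$, then by Lemma~\ref{bary} the process $(g_{m-j}(Z_j))_{0\leq j\leq m}$ is a martingale with geodesic jumps, in the sense that its jump directions have conditional mean zero. Martingales built from iterated barycenters appear in \cite{Pic2,St2,MN}, and forward and backward martingales were applied to Markov type in \cite{NPSS}. Here we use the fact that reversibility makes the variances $V(g_j)$ nonincreasing.

\begin{prop}\label{even}
For every $g\colon S\to M$ and $m\geq0$, we have $\cE_{2m}(g,g)\leq2mV(g)$.
\end{prop}

\begin{proof}
Given $Z_1$ and $Z_{n+1}$, the law of $Z_0$ is $P(Z_1,\cdot)$. Hence Lemma~\ref{bary}, applied at $g^*(Z_1)$ to a geodesic ending at $h(Z_{n+1})$, gives
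\[
\cE_{n+1}(g,h)\leq V(g)+\cE_n(g^*,h)\qquad(n\geq0)
\]
for every $h\colon S\to M$. Using this twice, together with the symmetry of $\cE_n$, we obtain $\cE_{n+2}(g,g)\leq2V(g)+\cE_n(g^*,g^*)$. Moreover $V(g^*)\leq\cE_1(g^*,g)=V(g)$. Since $\cE_0(g,g)=0$, the claim follows by induction on $m$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{main2}}\label{proofs}

We begin with Theorem~\ref{main2}, which is used in the rest of the section.

\subsection{Proof of Theorem \ref{main2}}

Denote the left-hand side of \eqref{bipolar} by $R$. The functions
\[
\varphi(t):=\E_I\left[\Phi(\gamma(t))-t^2|\gamma|^2\right],\qquad
\psi(t):=\E_I\left[\Psi(\gamma(t))-(1-t)^2|\gamma|^2\right]
\]
are concave and Lipschitz on $[0,1]$. Wherever both are differentiable, we set
\[
N_0(t):=\varphi(t)-t\varphi'(t)-\varphi(0),\qquad N_1(t):=\psi(t)+(1-t)\psi'(t)-\psi(1).
\]
These quantities are nonnegative by concavity.

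\begin{lem}\label{slide}
If $\varphi$ and $\psi$ are differentiable at $t\in(0,1)$, then
\begin{equation}\label{slideineq}
\begin{split}
R\leq{}&\E_I|\gamma|^2+\varphi(t)+(1-t)\varphi'(t)+\psi(t)-t\psi'(t)\\
&+2\left(\beta+\sqrt{(1+\tau_0)N_0(t)}\right)\sqrt{(1+\tau_1)(D+N_1(t))}.
\end{split}
\end{equation}
\end{lem}

\begin{proof}
Fix $i\in I$ and drop it from the notation. Take a short development at $\gamma(t)$ of $\gamma(0)$, $\gamma(1)$ and the supports of $\mu$ and $\nu$. The vectors $u(\gamma(0))$ and $u(\gamma(1))$ have lengths $t|\gamma|$ and $(1-t)|\gamma|$, and their distance is at least $|\gamma|$. Hence
\[
u(\gamma(0))=-t\xi,\qquad u(\gamma(1))=(1-t)\xi
\]
for a vector $\xi$ with $|\xi|=|\gamma|$. The curve $s\mapsto\Exp((s-t)\xi)$ is $|\gamma|$-Lipschitz and agrees with $\gamma$ at $s=0,t,1$. So it is a geodesic, and it equals $\gamma$ by Proposition~\ref{facts} (3). Put
\[
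\zeta:=\int u(a)\,\mu(da)+t\xi,\qquad\eta:=\int u(b)\,\nu(db)-(1-t)\xi.
\]
Since $\Exp$ is $1$-Lipschitz, for every vector $v$,
\begin{equation}\label{tangent}
\begin{split}
\Phi(\Exp(v))&\leq\Phi(\gamma(t))-2\ip{\zeta-t\xi}{v}+|v|^2,\\
\Psi(\Exp(v))&\leq\Psi(\gamma(t))-2\ip{\eta+(1-t)\xi}{v}+|v|^2.
\end{split}
\end{equation}
We carry out this construction for every $i\in I$.

Take $v=(s-t)\xi$ in \eqref{tangent} and average over $I$. This gives $\varphi(s)\leq\varphi(t)-2(s-t)\E_I\ip{\zeta}{\xi}$ and $\psi(s)\leq\psi(t)-2(s-t)\E_I\ip{\eta}{\xi}$ for all $s\in[0,1]$. Therefore
\begin{equation}\label{deriv}
\varphi'(t)=-2\E_I\ip{\zeta}{\xi},\qquad\psi'(t)=-2\E_I\ip{\eta}{\xi}.
\end{equation}
From $d(a,b)\leq|u(a)-u(b)|$ and \eqref{deriv}, we obtain
\begin{equation}\label{Rbound}
\begin{split}
R&\leq\E_I\left[\Phi(\gamma(t))+\Psi(\gamma(t))-2\ip{\zeta-t\xi}{\eta+(1-t)\xi}\right]\\
&=\E_I|\gamma|^2+\varphi(t)+(1-t)\varphi'(t)+\psi(t)-t\psi'(t)-2\E_I\ip{\zeta}{\eta}.
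\end{split}
\end{equation}

It remains to estimate $\|\zeta\|_I$ and $\|\eta\|_I$. For $\kappa\geq0$, let $z:=\Exp(-t\xi+\kappa\zeta)$. Then $d(z,\gamma(0))\leq\kappa|\zeta|$, and by \eqref{tangent} and \eqref{deriv},
\[
\E_I\Phi(z)\leq\varphi(0)+N_0(t)+(\kappa^2-2\kappa)\|\zeta\|_I^2.
\]
Comparing this with \eqref{hyp0}, we get
\[
2\kappa\|\zeta\|_I(\|\zeta\|_I-\beta)-(1+\tau_0)\kappa^2\|\zeta\|_I^2\leq N_0(t).
\]
Optimizing in $\kappa$ yields $\|\zeta\|_I\leq\beta+\sqrt{(1+\tau_0)N_0(t)}$. Likewise, the points $z:=\Exp((1-t)\xi+\kappa\eta)$ satisfy $d(z,\gamma(1))\leq\kappa|\eta|$ and
\[
\E_I\Psi(z)\leq\psi(1)+N_1(t)+(\kappa^2-2\kappa)\|\eta\|_I^2.
\]
With $\kappa=1/(1+\tau_1)$, the hypothesis \eqref{hyp1} yields $\|\eta\|_I^2\leq(1+\tau_1)(D+N_1(t))$. Now \eqref{slideineq} follows from \eqref{Rbound} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
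The hypotheses remain true when $\beta$ and $D$ are increased, so by continuity we may assume $\beta,D>0$. Put $B:=\sqrt{(1+\tau_1)D}$ and
\[
W:=R-\E_I|\gamma|^2-\varphi(0)-\varphi'(0)-\psi(1)+\psi'(1).
\]
We have to show that $W\leq3.9\,\beta B$. For $r\in\R$ and $t=\e^r/(1+\e^r)$, define
\[
G(r):=\varphi'(0)-\frac{\varphi(t)-\varphi(0)}{t},\qquad
H(r):=-\psi'(1)-\frac{\psi(t)-\psi(1)}{1-t}.
\]
These functions are locally Lipschitz, and they are nonnegative by concavity. Since $dt/dr=t(1-t)$, for almost every $r$ we have
\[
G'(r)=\e^{-r}N_0(t)\geq0,\qquad H'(r)=-\e^{r}N_1(t)\leq0,
\]
and consequently
\begin{align*}
\varphi(t)+(1-t)\varphi'(t)&=\varphi(0)+\varphi'(0)-G(r)-G'(r),\\
\psi(t)-t\psi'(t)&=\psi(1)-\psi'(1)-H(r)+H'(r).
\end{align*}
Thus Lemma~\ref{slide} reads
\[
W+G+G'+H-H'\leq2\left(\beta+\sqrt{(1+\tau_0)\e^rG'}\right)\sqrt{B^2-(1+\tau_1)\e^{-r}H'}.
\]
Let $\tilde W$, $\tilde G$, $\tilde H$ be $W$, $G$, $H$ divided by $\beta B$, and translate the variable by setting $\e^{\tilde r}:=\e^rB/((1+\tau_1)\beta)$. Since $(1+\tau_0)(1+\tau_1)\leq2$, we obtain
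\[
\tilde W+\tilde G+\tilde G'+\tilde H-\tilde H'\leq2\left(1+\sqrt{2\e^{\tilde r}\tilde G'}\right)\sqrt{1-\e^{-\tilde r}\tilde H'}
\]
almost everywhere. Proposition~\ref{onevar} in Section~\ref{appendix} gives $\tilde W<3.9$.
\end{proof}

\subsection{Proof of Theorem \ref{main} for $n\neq3$}

Fix the chain and the map $f$. The case $n=1$ is trivial. For even $n$, the inequality \eqref{mainineq} follows from Proposition~\ref{even}, because $V(f)\leq\cE_1(f,f)$.

For odd $n$ we need some notation. For $g,h\colon S\to M$, let $\bar d(g,h):=\cE_0(g,h)^{1/2}$, which is a metric on $M^S$. For $x\in S$, put
\[
\mu_x:=\sum_yP(x,y)\delta_{f(y)},\qquad\Phi_x(z):=\int d(z,a)^2\,\mu_x(da).
\]
Then $\cE_1(f,g)=\sum_x\pi_x\Phi_x(g(x))$. Choose $p(x)$ minimizing $\Phi_x+d(\cdot,f(x))^2$, and set
\[
\Delta_x:=\Phi_x(f(x))-\Phi_x(p(x))-d(p(x),f(x))^2\geq0.
\]
The proof is governed by the three nonnegative numbers
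\[
L:=\bar d(f,p),\qquad\Delta:=\sum_x\pi_x\Delta_x,\qquad\Theta:=\cE_1(f,p)-V(p).
\]
By definition,
\begin{equation}\label{energy}
\cE_1(f,p)=\cE_1(f,f)-\Delta-L^2.
\end{equation}
The minimality of $p(x)$ gives, for all $z\in M$,
\begin{align}
\Phi_x(z)&\geq\Phi_x(f(x))-\Delta_x-d(z,f(x))^2,\label{minf}\\
\Phi_x(z)&\geq\Phi_x(p(x))-2d(f(x),p(x))\,d(z,p(x))-d(z,p(x))^2,\label{minp}
\end{align}
where the triangle inequality is used for \eqref{minp}.

Our first application of Theorem~\ref{main2} is to geodesics which span $n-1$ steps of the chain. Reversing time makes the two derivative terms cancel.

\begin{prop}\label{chord}
For every odd $n\geq3$,
\[
\cE_n(f,f)\leq n\,\cE_1(f,f)-n\Delta-(n-1)\Theta+(4.9-n)L^2.
\]
\end{prop}

\begin{proof}
Let $I=S\times S$ with the weights $\pi_xP^{n-1}(x,x')$, which are symmetric in $x$ and $x'$. Choose geodesics $\gamma_{xx'}$ from $p(x)$ to $p(x')$ in such a way that $\gamma_{x'x}$ is the reverse of $\gamma_{xx'}$. To the index $(x,x')$ we attach $\gamma_{xx'}$ and the measures $\mu:=\mu_x$ and $\nu:=\delta_{f(x')}$. By reversibility, the left-hand side of \eqref{bipolar} is $\cE_n(f,f)$.

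By \eqref{minp} and the Cauchy--Schwarz inequality, \eqref{hyp0} holds with $\beta=L$ and $\tau_0=1$. Since $\Psi\geq0$ and $\E_I\Psi(\gamma(1))=L^2$, the hypothesis \eqref{hyp1} holds with $D=L^2$ and $\tau_1=0$.

The term $-(\Psi\circ\gamma_{xx'})'(1)$ is the derivative of $d(\gamma_{x'x}(t),f(x'))^2$ at $t=0$. Exchanging $x$ and $x'$ in this term, we find
\[
\E_I\left[(\Phi\circ\gamma)'(0)-(\Psi\circ\gamma)'(1)\right]
=\sum_{x,x'}\pi_xP^{n-1}(x,x')\left.\frac{d}{dt}\right|_{t=0}\left[\Phi_x(\gamma_{xx'}(t))+d(\gamma_{xx'}(t),f(x))^2\right].
\]
This is nonpositive by Lemma~\ref{bary} and the choice of $p(x)$. Hence Theorem~\ref{main2} gives
\[
\cE_n(f,f)\leq\cE_{n-1}(p,p)+\cE_1(f,p)+L^2+3.9L^2.
\]
By Proposition~\ref{even}, $\cE_{n-1}(p,p)\leq(n-1)(\cE_1(f,p)-\Theta)$. Substituting \eqref{energy}, we obtain the claim.
\end{proof}

Proposition~\ref{chord} proves \eqref{mainineq} for every odd $n\geq5$.

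\subsection{Proof of Theorem \ref{main} for $n=3$}

For $n=3$, Proposition~\ref{chord} suffices unless $\Delta$ and $\Theta$ are small compared with $L^2$. In that case we apply Theorem~\ref{main2} to the middle jump of the path. Throughout this subsection we assume $L>0$ and put
\[
B:=\sqrt{2\Delta},\qquad\beta:=\max\{L,B\}.
\]

As in Ekeland's variational principle \cite{Ek}, we choose $k\colon S\to M$ minimizing
\[
g\mapsto\cE_1(f,g)+2\beta\,\bar d(g,p),
\]
and we set $\ell:=\bar d(k,p)$. Comparison with $p$ and with an arbitrary $g\colon S\to M$ gives
\begin{align}
\cE_1(f,k)+2\beta\ell&\leq\cE_1(f,p),\label{ek1}\\
\cE_1(f,g)&\geq\cE_1(f,k)-2\beta\,\bar d(g,k).\label{ek2}
\end{align}

For each $y\in S$, take a short development $\Exp_y$ at $f(y)$ of the points $f(x)$ and $k(x)$, $x\in S$. Denote the vectors corresponding to $f(x)$ and $k(x)$ by $u_{yx}$ and $w_{yx}$, respectively. Then
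\[
\gamma_{xy}(t):=\Exp_y((1-t)w_{yx})
\]
is a geodesic from $k(x)$ to $f(y)$. Let $\sigma_x$ be a geodesic from $k(x)$ to $p(x)$. Finally, define the mean jump directions
\[
b_y:=\sum_xP(y,x)u_{yx},\qquad\alpha_y:=\sum_xP(y,x)w_{yx},
\]
and write $\|b\|$ and $\|\alpha\|$ for their norms in $L^2(\pi)$. The next two lemmas control the two ends of the geodesics $\gamma_{xy}$.

\begin{lem}\label{endk}
We have
\begin{align}
\sum_{x,y,y'}\pi_xP(x,y)P(x,y')\ip{\gamma_{xy}}{\gamma_{xy'}}&\geq L^2,\label{Q}\\
\sum_{x,y}\pi_xP(x,y)\ip{\gamma_{xy}}{\sigma_x}&=-\beta\ell.\label{toward}
\end{align}
\end{lem}

\begin{proof}
Suppose that $k(x)$ minimizes $\Phi_x+\kappa\,d(\cdot,a)^2$ for some $\kappa>0$ and $a\in M$, and let $\sigma$ be a geodesic from $k(x)$ to $a$. Applying Lemma~\ref{bary} first to $\sigma$ and then to each $\gamma_{xy'}$, we obtain
\begin{equation}\label{balance}
\sum_yP(x,y)\ip{\gamma_{xy}}{\sigma}=-\kappa|\sigma|^2,\qquad
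\sum_{y,y'}P(x,y)P(x,y')\ip{\gamma_{xy}}{\gamma_{xy'}}=\kappa^2|\sigma|^2.
\end{equation}
If $\ell=0$, then $k=p$, and \eqref{balance} holds with $\kappa=1$ and $a=f(x)$. This gives equality in \eqref{Q}, and both sides of \eqref{toward} vanish.

If $\ell>0$, put $\kappa:=\beta/\ell$. Since $\kappa s^2\geq2\beta s-\beta\ell$ for all $s$, every $g\colon S\to M$ satisfies
\[
\cE_1(f,g)+\kappa\,\bar d(g,p)^2\geq\cE_1(f,g)+2\beta\,\bar d(g,p)-\beta\ell\geq\cE_1(f,k)+\kappa\ell^2.
\]
Hence $k(x)$ minimizes $\Phi_x+\kappa\,d(\cdot,p(x))^2$ for every $x$. By \eqref{balance} with $\sigma=\sigma_x$, the left-hand side of \eqref{Q} is $\kappa^2\ell^2=\beta^2\geq L^2$, and that of \eqref{toward} is $-\kappa\ell^2=-\beta\ell$.
\end{proof}

\begin{lem}\label{endf}
We have $\|b\|\leq B$ and $\|\alpha\|\leq2\ell+\sqrt\Theta$.
\end{lem}

\begin{proof}
Since $\Exp_y$ is $1$-Lipschitz, for every vector $v$,
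\begin{equation}\label{atf}
\Phi_y(\Exp_y(v))\leq\Phi_y(f(y))-2\ip{b_y}{v}+|v|^2.
\end{equation}
Taking $v=b_y/2$ and comparing with \eqref{minf}, we get $|b_y|^2\leq2\Delta_y$. Thus $\|b\|\leq B$.

Next let $\lambda\in(0,1)$. Put $g(y):=\Exp_y(\lambda\alpha_y)$ and $c_{xy}:=\gamma_{xy}(1-\lambda)=\Exp_y(\lambda w_{yx})$. By the triangle inequality, the Lipschitz property of $\Exp_y$ and Proposition~\ref{facts} (1),
\begin{align*}
d(g(y),p(x))^2&\leq\frac{d(g(y),c_{xy})^2}{\lambda}+\frac{d(c_{xy},p(x))^2}{1-\lambda}\\
&\leq\lambda|\alpha_y-w_{yx}|^2+(1-\lambda)|w_{yx}|^2+\frac{|\sigma_x|^2}{1-\lambda}-2\ip{\gamma_{xy}}{\sigma_x}.
\end{align*}
Average with the weights $\pi_xP(x,y)=\pi_yP(y,x)$. The average of $|w_{yx}|^2$ is $\cE_1(f,k)$, and that of $|\alpha_y-w_{yx}|^2$ is $\cE_1(f,k)-\|\alpha\|^2$. By \eqref{toward} and \eqref{ek1},
\[
V(p)\leq\cE_1(p,g)\leq\cE_1(f,k)-\lambda\|\alpha\|^2+\frac{\ell^2}{1-\lambda}+2\beta\ell
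\leq\cE_1(f,p)-\lambda\|\alpha\|^2+\frac{\ell^2}{1-\lambda}.
\]
That is, $\lambda\|\alpha\|^2\leq\Theta+\ell^2/(1-\lambda)$. We may assume $\|\alpha\|>2\ell$. Take $\lambda=1-\ell/\|\alpha\|$ if $\ell>0$, and let $\lambda\to1$ if $\ell=0$. This gives
\[
(\|\alpha\|-2\ell)^2\leq\|\alpha\|(\|\alpha\|-2\ell)\leq\Theta.\qedhere
\]
\end{proof}

\begin{prop}\label{edge}
If $L>0$, then
\[
\cE_3(f,f)\leq3\,\cE_1(f,f)-4L^2-B^2+2B\sqrt\Theta+3.9\,B\max\{L,B\}.
\]
\end{prop}

\begin{proof}
Let $I=S\times S$ with the weights $\pi_xP(x,y)$. To the index $(x,y)$ we attach $\gamma_{xy}$ and the measures $\mu:=\mu_x$ and $\nu:=\mu_y$. Given $(Z_1,Z_2)=(x,y)$, the points $f(Z_0)$ and $f(Z_3)$ are independent with laws $\mu_x$ and $\mu_y$. So the left-hand side of \eqref{bipolar} is $\cE_3(f,f)$.

By \eqref{minf}, the hypothesis \eqref{hyp1} holds with $D=\Delta$ and $\tau_1=1$. We claim that \eqref{hyp0} holds with the present $\beta$ and $\tau_0=0$. Given a family $(z_{xy})$, choose independent random states $Y_x$, $x\in S$, with laws $P(x,\cdot)$, and apply \eqref{ek2} to the random map $g(x):=z_{xY_x}$. The expectation of $\cE_1(f,g)$ is $\E_I\Phi(z)$. By Jensen's inequality, the expectation of $\bar d(g,k)$ is at most $\|d(z,\gamma(0))\|_I$. This proves the claim.

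Now we estimate the derivative terms. By Proposition~\ref{facts} (1),
\[
(\Phi_x\circ\gamma_{xy})'(0)\leq-2\sum_{y'}P(x,y')\ip{\gamma_{xy}}{\gamma_{xy'}},
\]
and the average of the right-hand side over $I$ is at most $-2L^2$ by \eqref{Q}. By \eqref{atf},
\[
-(\Phi_y\circ\gamma_{xy})'(1)\leq-2\ip{b_y}{w_{yx}},
\]
and the average of the right-hand side is $-2\sum_y\pi_y\ip{b_y}{\alpha_y}$. This is at most $2B(2\ell+\sqrt\Theta)$ by Lemma~\ref{endf}.

Since $\E_I|\gamma|^2=\E_I\Phi(\gamma(0))=\cE_1(f,k)$ and $\E_I\Psi(\gamma(1))=\cE_1(f,f)$, Theorem~\ref{main2} gives
\[
\cE_3(f,f)\leq2\,\cE_1(f,k)+\cE_1(f,f)-2L^2+4B\ell+2B\sqrt\Theta+3.9\,\beta B.
\]
By \eqref{ek1} and \eqref{energy},
\[
2\,\cE_1(f,k)\leq2\,\cE_1(f,f)-B^2-2L^2-4\beta\ell.
\]
As $\beta\geq B$, the terms containing $\ell$ have a nonpositive sum, and the proposition follows.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
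Suppose that $\cE_3(f,f)>3\,\cE_1(f,f)$. Proposition~\ref{chord} gives $3\Delta+2\Theta<1.9L^2$. In particular $L>0$, and after rescaling the metric we may assume $L=1$. Then Propositions~\ref{chord} and \ref{edge} give
\begin{align}
1.5B^2+2\Theta&<1.9,\label{fin1}\\
4&<2B\sqrt\Theta+3.9\,B\max\{1,B\}-B^2.\label{fin2}
\end{align}
If $B\geq1$, we use $2B\sqrt\Theta\leq B^2/4+4\Theta$ and \eqref{fin1}. The right-hand side of \eqref{fin2} is then at most
\[
3.15B^2+4\Theta\leq2.1\,(1.5B^2+2\Theta)<3.99.
\]
If $B\leq1$, we use $2B\sqrt\Theta\leq B^2/2+2\Theta$ and \eqref{fin1}. The right-hand side of \eqref{fin2} is then less than
\[
1.9+3.9B-2B^2\leq1.9+\frac{3.9^2}{8}<3.81.
\]
In both cases \eqref{fin2} is contradicted. Hence \eqref{mainineq} holds for all $n$.

Finally, consider the chain which switches between two distinct points of $M$ with probability $\varepsilon$ at each step. For this chain,
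\[
\frac{\cE_n(f,f)}{\cE_1(f,f)}=\frac{1-(1-2\varepsilon)^n}{2\varepsilon}\to n\qquad(\varepsilon\to0).
\]
Therefore $M_2(M,n)=1$.
\end{proof}

\begin{ex}
Let $\Sigma$ be an Alexandrov space of curvature at least $1$ and diameter at most $\pi$. The Euclidean cone over $\Sigma$ has nonnegative curvature \cite{AKP}, and the squared distance between the points of radius $1$ over $a,b\in\Sigma$ is $2-2\cos d(a,b)$. Applying Theorem~\ref{main} to the cone, we obtain
\[
1-\E\left[\cos d(f(Z_0),f(Z_n))\right]\leq n\left(1-\E\left[\cos d(f(Z_0),f(Z_1))\right]\right)
\]
for every $f\colon S\to\Sigma$ and every $n\geq1$. For the round sphere this is Ball's inequality in the ambient Euclidean space. Thus the inequality persists under the lower curvature bound alone.
\end{ex}

\section{Appendix: A differential inequality in one variable}\label{appendix}

In this section we prove the elementary estimate used in the proof of Theorem~\ref{main2}. We do not claim that the constant is optimal.

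\begin{prop}\label{onevar}
Let $G,H\colon\R\to[0,\infty)$ be locally Lipschitz functions with $G'\geq0\geq H'$ almost everywhere. Suppose that $W\in\R$ satisfies
\begin{equation}\label{ode}
W+G+G'+H-H'\leq2\left(1+\sqrt{2\e^rG'}\right)\sqrt{1-\e^{-r}H'}
\end{equation}
for almost every $r\in\R$. Then $W<3.9$.
\end{prop}

We shall integrate \eqref{ode} against a suitable density. Write $r=s-9/4$ with $0<s\leq3$, and put
\[
\rho(s):=\e^{s-9/4},\qquad q(s):=\min\{1,\rho(s)\},\qquad
m(s):=\begin{cases}4s/9,&0<s\leq2,\\ 2s^2/9,&2\leq s\leq3.\end{cases}
\]

\begin{lem}\label{weights}
For $0<s\leq3$,
\[
\frac{4s}{m}\leq9+2s-s^2,\qquad\frac q\rho+m\leq1+\frac s2.
\]
\end{lem}

\begin{proof}
For $s\leq2$, the first inequality reads $9\leq9+2s-s^2$. For $2\leq s\leq3$, it is equivalent to $(s-2)(9-s^2)\geq0$.

For $s\leq9/4$ we have $q=\rho$ and $m\leq s/2$, which gives the second inequality. For $9/4\leq s\leq3$ we have $q=1$, and the second inequality is equivalent to
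\[
\e^{s-9/4}\left(1+\frac s2-\frac{2s^2}9\right)\geq1.
\]
The second factor is positive and concave on $[9/4,3]$, so the left-hand side is log-concave. Its values at the two endpoints are $1$ and $\e^{3/4}/2>1$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onevar}]
We regard $G$ and $H$ as functions of $s$. Put $u:=\sqrt{2\rho G'}$ and $v:=\sqrt{1+|H'|/\rho}$. By the inequality of arithmetic and geometric means,
\begin{equation}\label{amgm}
2(1+u)v\leq\frac1q+qv^2+\frac{u^2}{\rho m}+\rho mv^2
=q+\frac1q+\rho m+\frac2m\,G'+\left(\frac q\rho+m\right)|H'|.
\end{equation}
The function $2s/9$ is a probability density on $[0,3]$. Since $G(s)\geq\int_0^sG'$ and $H(s)\geq\int_s^3|H'|$, Fubini's theorem gives
\begin{equation}\label{fubini}
\int_0^3\frac{2s}9\,(G+G'+H+|H'|)\,ds\geq\int_0^3\left[\frac{9+2s-s^2}{9}\,G'+\frac{2s}9\left(1+\frac s2\right)|H'|\right]ds.
\end{equation}
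Multiply \eqref{ode} by $2s/9$, integrate over $[0,3]$, and use \eqref{amgm}. By Lemma~\ref{weights} and \eqref{fubini}, the terms containing $G'$ and $H'$ on the right are absorbed by the left-hand side. Hence
\[
W\leq\int_0^3\frac{2s}9\left(q+\frac1q\right)ds+\int_0^3\frac{2s}9\,\rho m\,ds.
\]
The first integral equals
\[
2+\frac29\int_0^{9/4}s\left(\e^{9/4-s}+\e^{s-9/4}-2\right)ds=2+\frac29\left(\e^{9/4}+\e^{-9/4}-\frac{113}{16}\right),
\]
and the second equals
\[
\e^{-9/4}\left(\frac8{81}\int_0^2s^2\e^s\,ds+\frac4{81}\int_2^3s^3\e^s\,ds\right)=\e^{-9/4}\,\frac{48\e^3+8\e^2-16}{81}.
\]
Since $\e^{9/4}<9.488$, $\e^{-9/4}<0.1054$, $\e^2<7.39$ and $\e^3<20.09$, the first integral is less than $2.563$ and the second is less than $1.312$. Therefore $W<3.875<3.9$.
\end{proof}

\end{document}
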